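\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\CC}{\mathbb C}
\newcommand{\ov}{\overline}
\newcommand{\p}{\partial}

\title{\bf Flattening a non-degenerate CR singular point by the maximum principle}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\noindent{\bf Abstract}: We give a short proof of the Fang--Huang flattening theorem for a real analytic submanifold of real codimension two in $\CC^{n+1}$, $n\ge2$, which has a non-degenerate CR singular point and non-minimal CR points. After complexification, the foliation by CR orbits is described by one meromorphic function. The maximum principle shows that this function has no poles, and the classical Frobenius theorem then gives the flattening. No elliptic direction is needed, so the case in $\CC^3$ left open by Fang and Huang is settled as well. Their quadratic flattening theorem for smooth submanifolds follows by scaling.

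\tableofcontents

\section{Introduction}

Let $M\subset\CC^{n+1}$ be a smooth submanifold of real codimension two. A point of $M$ is a CR point if $\dim T^{(1,0)}M$ is constant near it, and is CR singular otherwise. For surfaces in $\CC^2$, Bishop [Bis] found that an elliptic CR singular point gives rise to a family of attached holomorphic disks. The Levi-flat hypersurface which they fill, and its regularity, were studied by Kenig--Webster [KW], Moser--Webster [MW] and Huang--Krantz [HK]. For $n\ge2$, a submanifold can bound a Levi-flat hypersurface only if its CR points are non-minimal. Whether this condition suffices near a CR singular point was investigated by Dolbeault--Tomassini--Zaitsev [DTZ], Huang--Yin [HY1-2] and Fang--Huang [FH].

Near a CR singular point $p$, choose holomorphic coordinates $(z,w)\in\CC^n\times\CC$ centered at $p$ in which $M$ is a graph
\begin{equation}\label{graph}
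w=F(z,\ov z)=q(z,\ov z)+O(|z|^3),
\end{equation}
with $q$ a homogeneous quadratic polynomial. Put ${\mathcal B}=\big(F_{z_j\ov z_l}(0)\big)$.

\begin{definition}
(A). The point $p$ is non-degenerate if $\det{\mathcal B}\ne0$.
(B). $(M,p)$ is quadratically flattenable if the coordinates in (\ref{graph}) can be chosen with $q$ real-valued. It can be holomorphically flattened if they can be chosen with $F$ real-valued.
(C). $M$ is non-minimal at a CR point if it contains a CR submanifold through that point which has smaller dimension and the same CR dimension.
\end{definition}

Our first statement is [FH, Theorem 1.2].

\begin{theorem}\label{quad}
Let $M\subset\CC^{n+1}$, $n\ge2$, be a smooth submanifold of real codimension two, and let $p$ be a non-degenerate CR singular point. If the CR points of $M$ near $p$ are non-minimal, then $(M,p)$ is quadratically flattenable.
\end{theorem}

The main result of Fang and Huang, [FH, Theorem 1.3], is that a real analytic $M$ with these properties can be holomorphically flattened, unless $n=2$ and the quadratic part can be brought to the form
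\begin{equation}\label{exc}
q=|z_1|^2-|z_2|^2+\lambda(z_1^2+\ov z_1^2+z_2^2+\ov z_2^2),\qquad \lambda\ge\tfrac12 .
\end{equation}
This is the case in which $M$ has no elliptic direction. It is recorded as unresolved in [LNR, \S6], and the recent survey [GS] states the theorem with the hypothesis of an elliptic direction. We prove the theorem with no exception.

\begin{theorem}\label{main}
Let $M\subset\CC^{n+1}$, $n\ge2$, be a real analytic submanifold of real codimension two, and let $p$ be a non-degenerate CR singular point. Then $(M,p)$ can be holomorphically flattened if and only if the CR points of $M$ near $p$ are non-minimal.
\end{theorem}

\begin{corollary}\label{plateau}
If these equivalent conditions hold, then $M$ is, near $p$, the boundary of a Levi-flat hypersurface $\widehat M$ which is real analytic up to $M$. The leaves of $\widehat M$ lie in the level sets of a holomorphic function whose differential at $p$ is non-zero.
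\end{corollary}

At a definite CR singular point, Fang and Huang also deduce from the flattening a description of the local hull of holomorphy [FH, Corollary 1.4]. We do not repeat that deduction.

The proof in [FH] first obtains Theorem \ref{quad} by a computation for each non-flat normal form in Coffman's list [Co]. It then slices $M$ into elliptic Bishop surfaces and applies [HY1], which rests on the disk constructions of [KW] and [HK]. This needs a second case analysis when $n=2$, and the case of two parabolic Bishop invariants needs the formal theory of [HY2].

The proof below treats all $n\ge2$ and all quadratic parts at once. Its only tools are the Frobenius theorem and textbook facts on holomorphic functions and analytic sets, for which see [Ch]. Several of its ingredients are known. Working on the complexification of $M$ goes back to [MW]. Turning non-minimality into an analytic identity is also the first step in [HY2] and [FH]. Lebl, Noell and Ravisankar [LNR] proved that real analytic CR functions extend holomorphically across $p$, and used this to reduce flattening to the existence of a first integral of the CR orbits near $p$. The difficulty is to produce that first integral. The new step, Proposition \ref{nopoles}, overcomes it by the maximum principle.

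The paper is organized as follows. In \S2 we describe the CR orbits by an integrable meromorphic one-form. In \S3 we show that this form is holomorphic. In \S4 we give a short proof of the extension lemma for CR functions and then prove Theorem \ref{main} and Corollary \ref{plateau}. In \S5 we deduce Theorem \ref{quad}.

\section{Non-minimality and an integrable one-form}

Let $M$ be given by (\ref{graph}), with $n\ge2$ and $\det{\mathcal B}\ne0$. We use $z$ as a coordinate on $M$. The tangent vectors of type $(0,1)$ are then the vectors $\sum c_j\,\p/\p\ov z_j$ which annihilate $F$. Since $\ov\p F$ vanishes on no open set near $0$, the CR points are the points where $\ov\p F\ne0$. Let $HM$ be the real bundle of complex tangent spaces over these points.

At a non-minimal point, the sections of $HM$ and their iterated brackets are all tangent to a submanifold of smaller dimension. Thus non-minimality implies the following condition, which is all that we shall use:
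\begin{quote}
(N)\quad At no CR point near $0$ do the sections of $HM$ and their iterated brackets span the tangent space of $M$.
\end{quote}
In \S\S2--4, $M$ is real analytic and satisfies (N), unless stated otherwise.

Replace $\ov z$ by an independent variable $\zeta$, so that $F(z,\zeta)$ is holomorphic near $0\in\CC^{2n}$. Write $d=d_z+d_\zeta$, and put
$$
u^*(z,\zeta)=\ov{u(\ov\zeta,\ov z)},\qquad G=F^*,\qquad \pi(z,\zeta)=(z,F(z,\zeta)).
$$
Then $G=\ov F$ when $\zeta=\ov z$. Define the $\CC^n$-valued functions
$$
x=(F_{\zeta_1},\dots,F_{\zeta_n}),\qquad y=(G_{z_1},\dots,G_{z_n}),\qquad \Phi=(F_{z_1},\dots,F_{z_n}).
$$
At the origin, $\p x/\p z={\mathcal B}^t$ and $\p y/\p\zeta=\ov{\mathcal B}^t$. Hence
\begin{equation}\label{coords}
(x,\zeta)\ \text{ and }\ (z,y)\ \text{ are holomorphic coordinate systems centered at }0.
\end{equation}
Derivatives in $z_j$ or $\zeta_j$ will always refer to the coordinates $(z,\zeta)$, and derivatives in $y_j$ to the coordinates $(z,y)$. Fix a small $r>0$ such that the coordinates $(z,y)$ are valid, and $F,G$ are holomorphic, near the closure of
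$$
\Omega=\{|z|<r,\ |y|<r\}.
$$
Here $|\cdot|$ is the Euclidean norm.

To a holomorphic function $k$ on an open subset of $\Omega$ we associate the one-form
\begin{equation}\label{omega}
\omega_k=d_\zeta F+k\,d_zG=dF-\sum_{j=1}^n\phi_j\,dz_j,\qquad\text{where }\ \phi=\Phi-ky .
\end{equation}
The part of $\omega_k\wedge d\omega_k$ of degree two in $d\zeta$ is $-\sum_j d_\zeta F\wedge d_\zeta\phi_j\wedge dz_j$. So if $\omega_k$ is integrable, that is, if $\omega_k\wedge d\omega_k=0$, then
\begin{equation}\label{CR}
d_\zeta\phi_j\wedge d_\zeta F=0,\qquad j=1,\dots,n.
\end{equation}
This says that, where $d_\zeta F\ne0$, the vector $\phi$ is locally constant on the fibers of $\pi$.

Since $F$ is not a function of $z$ alone, we may number the variables so that $F_{y_1}\not\equiv0$. Put
$$
X=F_{y_2}\frac{\p}{\p y_1}-F_{y_1}\frac{\p}{\p y_2},\qquad
a=y_2X\Phi_1-y_1X\Phi_2,\qquad b=y_1F_{y_1}+y_2F_{y_2}.
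$$
The functions $a$ and $b$ are holomorphic on $\Omega$. Moreover $b\not\equiv0$, because $b$ is obtained from the Taylor series of $F$ by multiplying each monomial $z^\alpha y^\beta$ by $\beta_1+\beta_2$.

\begin{lemma}\label{mero}
For $k=a/b$, the form $\omega_k$ is integrable on $\Omega\setminus\{b=0\}$.
\end{lemma}

\begin{proof}
Take a non-empty open set of CR points $z$ near $0$ with $(z,\ov z)\in\Omega$. In it, choose a point $z^0$ at which the span in (N) has the largest dimension. Near $z^0$ these spans form an involutive real analytic distribution of constant rank less than $2n$. By the Frobenius theorem, there is a real-valued real analytic function $t$ near $z^0$ which is annihilated by $HM$ and has $dt\ne0$. Thus $\ov\p t=\mu\,\ov\p F$ for a real analytic function $\mu$. Since $t$ is real,
$$
dt=\mu\,\ov\p F+\ov\mu\,\p\ov F ,
$$
and in particular $\mu\ne0$. Complexify this identity near $(z^0,\ov z^0)$. It becomes $dt=\mu\,\omega_k$, where $k$ is the complexification of $\ov\mu/\mu$. Hence $\omega_k$ is integrable there, and (\ref{CR}) holds.

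The field $X$ annihilates $z$ and $F$, so by (\ref{CR}) it annihilates $\phi$. Therefore
$$
0=y_2X\phi_1-y_1X\phi_2=a-k\,(y_2Xy_1-y_1Xy_2)=a-kb ,
$$
since the two terms containing $Xk$ cancel. Thus $\omega_{a/b}$ is integrable on a non-empty open subset of the connected set $\Omega\setminus\{b=0\}$. The identity theorem completes the proof.
\end{proof}

\section{Removing the poles: a maximum principle argument}

We use the maximum principle in the following standard form. Let $\Gamma$ be a closed irreducible analytic subset of positive dimension of the ball $\{|y|<r\}$. Then $\Gamma$ is not compact, and every holomorphic function $\kappa$ on $\Gamma$ satisfies
$$
\sup_\Gamma|\kappa|\le\limsup_{y\in\Gamma,\ |y|\to r}|\kappa(y)| .
$$

\begin{proposition}\label{nopoles}
The function $k=a/b$ extends holomorphically to a neighborhood of the origin.
\end{proposition}

\begin{proof}
We work in the coordinates $(z,y)$. Put $C=\sup_\Omega|\Phi|$. Let $(z,y^0)\in\Omega$ satisfy
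\begin{equation}\label{generic}
|y^0|<r/2,\qquad b(z,y^0)\ne0,\qquad F(z,y^0)\ne F(z,0).
\end{equation}
We claim that $|k(z,y^0)|\le4C/r$.

Fix $z$ and omit it from the notation. Since $b(y^0)\ne0$, the level set
$$
\{y:\ |y|<r,\ F(y)=F(y^0)\}
$$
is smooth at $y^0$, of dimension $n-1\ge1$. Let $\Gamma$ be its irreducible component through $y^0$. By (\ref{generic}), $0\notin\Gamma$.

By Lemma \ref{mero} and (\ref{CR}), the vector $\phi=\Phi-ky$ is equal to a constant $c\in\CC^n$ on a neighborhood of $y^0$ in $\Gamma$. So the holomorphic functions
$$
(\Phi_j-c_j)\,y_l-(\Phi_l-c_l)\,y_j,\qquad 1\le j,l\le n,
$$
vanish on $\Gamma$ near $y^0$, and hence on all of $\Gamma$. Since $y\ne0$ on $\Gamma$, the quotients $(\Phi_j-c_j)/y_j$ patch together to a holomorphic function $\kappa$ on $\Gamma$, with
$$
\kappa(y)\,y=\Phi(y)-c,\qquad \kappa(y^0)=k(y^0).
$$
In particular, $|\kappa(y)|\le(C+|c|)/|y|$. On the other hand, $c=\Phi(y^0)-k(y^0)y^0$ gives $|c|\le C+\frac r2|k(y^0)|$. By the maximum principle,
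$$
|k(y^0)|\le\frac{C+|c|}{r}\le\frac{2C}{r}+\frac12\,|k(y^0)| .
$$
This proves the claim.

Thus $k$ is bounded on $\{|z|<r,\ |y|<r/2\}$ outside the zero set of the holomorphic function $b(z,y)\,\big(F(z,y)-F(z,0)\big)$, which is not identically zero. Riemann's removable singularity theorem now gives the extension.
\end{proof}

\begin{remark}\rm
Non-degeneracy was used to make $y$ a coordinate on the slices $z=\text{const}$. For the degenerate submanifold $w=z_1\ov z_2$ of [FH, Example 3.3], which is non-minimal and cannot be flattened, one has $y=(0,\zeta_1)$. The first integral $t=|z_2|^2$ then gives $k=z_1\zeta_2/(z_2\zeta_1)$, which does have poles.
\end{remark}

\section{Holomorphic flattening}

\subsection{Extension of CR functions}

The following lemma is a special case of [LNR, Theorem 1.1], and also of a factorization theorem of Malgrange [Mal]. We give a direct proof, which does not use (N).

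\begin{lemma}\label{ext}
Let $u$ be holomorphic near $0\in\CC^{2n}$, with $d_\zeta u\wedge d_\zeta F=0$. Then $u=U\circ\pi$ near $0$, for a function $U(z,w)$ holomorphic near $0\in\CC^{n+1}$.
\end{lemma}

\begin{proof}
Let $\Delta$ be a small polydisk centered at $0$ in the coordinates $(x,\zeta)$ of (\ref{coords}). The hypothesis gives $x_1u_{\zeta_j}=x_ju_{\zeta_1}$ for all $j$. Taking $j=2$, we see that $u_{\zeta_1}$ vanishes on $\{x_1=0\}$. So $u_1=u_{\zeta_1}/x_1$ is holomorphic on $\Delta$, and $d_\zeta u=u_1\,d_\zeta F$. Applying $d_\zeta$ shows that $u_1$ satisfies the same hypothesis as $u$. By induction, we obtain holomorphic functions $u_0=u,u_1,u_2,\dots$ on $\Delta$ with
\begin{equation}\label{rec}
d_\zeta u_m=u_{m+1}\,d_\zeta F .
\end{equation}

Near a point of $\Delta$ where $x\ne0$, the functions $z_1,\dots,z_n,F$ are part of a coordinate system, and $du$ is a combination of their differentials. Hence $u=V(z,F)$ near that point, for some holomorphic $V(z,w)$. By (\ref{rec}), $u_m=(\p_w^mV)(z,F)$. The Cauchy estimates then give a neighborhood of the point and a constant $K$ such that
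\begin{equation}\label{cauchy}
|u_m|\le m!\,K^{m+1}\quad\text{for all }m .
\end{equation}
The distinguished boundary of a smaller concentric polydisk $\Delta'$ is compact and lies in $\{x\ne0\}$. So (\ref{cauchy}) holds on it with a single $K$, and hence on $\Delta'$ by the maximum principle. Consequently the series
$$
U=\sum_{m=0}^\infty\frac{u_m(z,\zeta)}{m!}\,\big(w-F(z,\zeta)\big)^m
$$
defines a holomorphic function of $(z,\zeta,w)$ near $0$. By (\ref{rec}), the series for $d_\zeta U$ telescopes to zero. Thus $U$ depends only on $(z,w)$, and setting $w=F$ gives $U\circ\pi=u$.
\end{proof}

\subsection{Proof of Theorem \ref{main}}

\begin{proposition}\label{real}
Let $M$ be real analytic and given by (\ref{graph}), with $n\ge2$ and $\det{\mathcal B}\ne0$. If (N) holds, then there is a function $h(z,w)$, holomorphic near $0$ and real-valued on $M$, with $h(0)=0$, $h_z(0)=0$ and $h_w(0)\ne0$.
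\end{proposition}

\begin{proof}
By Lemma \ref{mero} and Proposition \ref{nopoles}, there is a function $k$, holomorphic near $0$, for which $\omega_k$ is integrable. By (\ref{CR}) and Lemma \ref{ext}, $\phi_j=P_j\circ\pi$ with $P_j(z,w)$ holomorphic near $0$. So (\ref{omega}) reads
$$
\omega_k=\pi^*\eta,\qquad \eta=dw-\sum_{j=1}^nP_j\,dz_j .
$$
The map $\pi$ is a submersion on the dense open set $\{x\ne0\}$. Hence $\eta\wedge d\eta$ vanishes on open sets arbitrarily close to $0$, and therefore identically. Since $\eta$ does not vanish at $0$, the Frobenius theorem gives a holomorphic function $f(z,w)$ near $0$ with
$$
f(0)=0,\qquad f_w(0)\ne0,\qquad df=f_w\,\eta .
$$

Put $u=f\circ\pi$. Then $du$ is a multiple of $\omega_k=d_\zeta F+k\,d_zG$, so $d_zu\wedge d_zG=0$. The involution $*$ exchanges the roles of $z$ and $\zeta$ and takes $G$ to $F$. It therefore turns this identity into $d_\zeta u^*\wedge d_\zeta F=0$. By Lemma \ref{ext} again, $u^*=g\circ\pi$ with $g(z,w)$ holomorphic near $0$. Setting $\zeta=\ov z$, we obtain $g=\ov f$ on $M$.

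Thus $h_1=(f+g)/2$ and $h_2=(f-g)/(2i)$ are holomorphic, vanish at $0$, and are real-valued on $M$. As $f=h_1+ih_2$, one of them, say $h$, has $h_w(0)\ne0$. Finally, the linear part of the real-valued function $h(z,F(z,\ov z))$ is $\sum_j h_{z_j}(0)z_j$. This can be real-valued only if $h_z(0)=0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
If the CR points near $p$ are non-minimal, then (N) holds. With $h$ as in Proposition \ref{real}, the map $(z,w)\mapsto(z,h(z,w))$ is biholomorphic near $0$. It takes $M$ to the graph of the real-valued function $h(z,F(z,\ov z))=O(|z|^2)$, and so it flattens $M$.

Conversely, suppose that $F$ is real-valued. At the CR points, $dF\ne0$ and $HM$ annihilates $F$. So the level sets of $F$ are real hypersurfaces of $M$ of CR dimension $n-1$, and $M$ is non-minimal at these points.
\end{proof}

\begin{proof}[Proof of Corollary \ref{plateau}]
In coordinates where $F$ is real-valued, take
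$$
\widehat M=\{\operatorname{Im}w=0,\ \operatorname{Re}w\ge F(z,\ov z)\}.
$$
Its boundary is $M$, and its leaves lie in the level sets of $w$.
\end{proof}

\section{Proof of Theorem \ref{quad}}

Now let $M$ be smooth, given by (\ref{graph}) with $\det{\mathcal B}\ne0$, and non-minimal at its CR points near $0$. We first show that the quadric $M_0=\{w=q(z,\ov z)\}$ satisfies (N).

The linear map $(z,w)\mapsto(z/\epsilon,w/\epsilon^2)$ takes $M$ to the graph $M_\epsilon$ of
$$
F^\epsilon(z,\ov z)=\epsilon^{-2}F(\epsilon z,\epsilon\ov z).
$$
As $\epsilon\to0^+$, $F^\epsilon$ converges to $F^0=q$ with all derivatives on compact sets. Let $z^0$ be a CR point of $M_0$, say with $q_{\ov z_1}(z^0)\ne0$. For small $\epsilon\ge0$, the real and imaginary parts of
$$
F^\epsilon_{\ov z_1}\frac{\p}{\p\ov z_j}-F^\epsilon_{\ov z_j}\frac{\p}{\p\ov z_1},\qquad j=2,\dots,n,
$$
form a frame of $HM_\epsilon$ near $z^0$. If finitely many of these fields and their iterated brackets spanned the tangent space at $z^0$ for $\epsilon=0$, they would do so for all small $\epsilon>0$. This would contradict the non-minimality of $M$ at the CR point $\epsilon z^0$. So $M_0$ satisfies (N).

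The quadric $M_0$ is real analytic and has the same matrix ${\mathcal B}$ as $M$. Let $h$ be the function given by Proposition \ref{real} for $M_0$. The biholomorphism $(z,w)\mapsto(z,h(z,w))$ takes $M$ to the graph of
$$
h(z,F(z,\ov z))=h(z,q(z,\ov z))+O(|z|^3).
$$
The first term on the right is real-valued and $O(|z|^2)$. Hence the quadratic part of the new defining function is real-valued, which proves Theorem \ref{quad}. \qed

\bigskip
\centerline{\bf REFERENCES}
\medskip

\noindent [Bis]: E. Bishop, Differentiable manifolds in complex Euclidean space, {\it Duke Math. J.} 32, 1--21, 1965.

\noindent [Ch]: E. M. Chirka, {\it Complex Analytic Sets}, Kluwer, Dordrecht, 1989.

\noindent [Co]: A. Coffman, CR singularities of real fourfolds in $\CC^3$, {\it Illinois J. Math.} 53, 939--981, 2009.

\noindent [DTZ]: P. Dolbeault, G. Tomassini and D. Zaitsev, On Levi-flat hypersurfaces with prescribed boundary, {\it Pure Appl. Math. Q.} 6, 725--753, 2010.

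\noindent [FH]: H. Fang and X. Huang, Flattening a non-degenerate CR singular point of real codimension two, {\it Geom. Funct. Anal.} 28, 289--333, 2018. Statement numbers refer to arXiv:1703.09135.

\noindent [GS]: X. Gong and L. Stolovitch, A survey on normal forms of real submanifolds with CR singularity, arXiv:2605.13157, 2026.

\noindent [HK]: X. Huang and S. Krantz, On a problem of Moser, {\it Duke Math. J.} 78, 213--228, 1995.

\noindent [HY1]: X. Huang and W. Yin, Flattening of CR singular points and analyticity of the local hull of holomorphy I, {\it Math. Ann.} 365, 381--399, 2016.

\noindent [HY2]: X. Huang and W. Yin, Flattening of CR singular points and analyticity of the local hull of holomorphy II, {\it Adv. Math.} 308, 1009--1073, 2017.

\noindent [KW]: C. Kenig and S. Webster, The local hull of holomorphy of a surface in the space of two complex variables, {\it Invent. Math.} 67, 1--21, 1982.

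\noindent [LNR]: J. Lebl, A. Noell and S. Ravisankar, A CR singular analogue of Severi's theorem, {\it Math. Z.} 299, 2021; arXiv:1909.04752.

\noindent [Mal]: B. Malgrange, Frobenius avec singularit\'es. 2. Le cas g\'en\'eral, {\it Invent. Math.} 39, 67--89, 1977.

\noindent [MW]: J. Moser and S. Webster, Normal forms for real surfaces in $\CC^2$ near complex tangents and hyperbolic surface transformations, {\it Acta Math.} 150, 255--296, 1983.

\end{document}
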